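\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint,enumitem}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mat}{\R^{N\times n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\CC}{\operatorname{C}}
\newcommand{\LL}{\operatorname{L}}
\newcommand{\WW}{\operatorname{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\qc}{\mathrm{qc}}

\begin{document}
\title[Partial regularity and its failure for local minimizers]{Partial regularity and its failure for strong local minimizers of quasiconvex integrals}
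\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For strongly quasiconvex integrands $F(x,u,z)$ of $p$-growth, the partial regularity of $\WW^{1,q}$-local minimizers is known under the a priori hypothesis $u\in\WW^{1,q}_{\mathrm{loc}}$. We show that this hypothesis cannot be dropped for any $q>p\ge2$ in any dimension $n\ge2$: there are a smooth integrand $F=F(z)$ and a strict $\WW^{1,q}$-local minimizer whose singular set has almost the full measure of the domain. We also show that the hypothesis can be weakened to the smallness of a Morrey quantity. For $p<q<np/(n-1)$ this quantity is bounded in our example, so smallness cannot be relaxed to finiteness.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns local minimizers of
\[
\F(u):=\int_\Omega F(x,u,\nabla u)\dd x,\qquad u\in\WW^{1,p}(\Omega,\R^N),
\]
where $\Omega\subseteq\R^n$ is bounded and open, $n\ge2$ and $p\ge2$. We call $u$ a $\WW^{1,q}$-\textbf{local minimizer} with radius $\delta>0$ if $\F(u)\le\F(u+\varphi)$ whenever $\varphi\in\WW^{1,q}_0(\Omega,\R^N)$ and $\|\nabla\varphi\|_{\LL^q}<\delta$. With $V(z):=(|z|^2+|z|^p)^{1/2}$, our hypotheses are those of \cite{CC21}:
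\begin{enumerate}[start=0,label={(H\arabic*)}]
\item $F$ is continuous, of class $\CC^2$ in $z$, and $F_{zz}$ is continuous.
\item $|F(x,u,z)|\le L(1+|z|^p)$.
\item There is $c>0$ such that, for all $(x_0,u_0,z_0)$ and $\varphi\in\WW^{1,p}_0(\Omega,\R^N)$,
\[
\int_\Omega\big(F(x_0,u_0,z_0+\nabla\varphi)-F(x_0,u_0,z_0)\big)\dd x\ge c\int_\Omega|V(\nabla\varphi)|^2\dd x.
\]
\item $F(x,u,z)\ge G(z)$, where $G$ is continuous and satisfies the inequality in (H2) with $|\nabla\varphi|^p$ in place of $|V(\nabla\varphi)|^2$.
\item For some $\beta\in(0,\frac12)$ and some increasing function $\rho$,
\[
|F(x,u,z)-F(y,v,z)|\le c\min\big\{1,\rho(|v|)(|x-y|^2+|u-v|^2)^\beta\big\}(1+|z|^p).
\]
\end{enumerate}

Absolute minimizers are partially regular by the work of Evans \cite{Eva86}, Giaquinta and Modica \cite{GM86} and Acerbi and Fusco \cite{AF87}; for the size of their singular sets see \cite{DKMS}. In contrast, extremals and even $\WW^{1,\infty}$-local minimizers can be nowhere $\CC^1$ \cite{MS03,KT,Sze04}. Kristensen and Taheri \cite{KT} treated the intermediate case $q<\infty$ for $F=F(z)$. They proved partial regularity of those $\WW^{1,q}$-local minimizers that belong to $\WW^{1,q}_{\mathrm{loc}}$. Their theorem has been extended to other growth conditions \cite{CN03,ScSc,Irv} and to $x$-dependent integrands \cite{CC17}.

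The general case is due to Campos Cordero. Put $E(x,r):=\fint_{B(x,r)}|V(\nabla u-(\nabla u)_{x,r})|^2$, and let $\Omega_0$ be the set of points at which $\limsup_{r\to0}(|(u)_{x,r}|+|(\nabla u)_{x,r}|)<\infty$ and $\liminf_{r\to0}E(x,r)=0$. The main theorem of \cite{CC21} says that, under (H0)--(H4) and for $2\le q<\infty$, every $\WW^{1,q}$-local minimizer $u\in\WW^{1,p}\cap\WW^{1,q}_{\mathrm{loc}}$ satisfies
\begin{equation}\label{R}
\Omega_0\text{ is open},\qquad|\Omega\setminus\Omega_0|=0,\qquad u\in\CC^{1,\beta}_{\mathrm{loc}}(\Omega_0,\R^N).
\end{equation}
The hypothesis $u\in\WW^{1,q}_{\mathrm{loc}}$ is void for $q\le p$. Whether it is needed for $q>p$ is left open in \cite{CC21}, and to our knowledge this was unknown even for $F=F(z)$. We first show that it can be weakened.

\begin{theorem}\label{T1}
Let $F$ satisfy \textup{(H0)--(H4)} and let $p<s\le q<\infty$. There is $\eps_0=\eps_0(F,n,N,p,s)>0$ with the following property. If $u\in\WW^{1,p}\cap\WW^{1,s}_{\mathrm{loc}}$ is a $\WW^{1,q}$-local minimizer with radius $\delta$ and
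\begin{equation}\label{Mor}
\limsup_{r\to0}\ \sup_{x\in C}\ |B_r|^{\frac1q}\Big(\fint_{B(x,r)}|\nabla u|^s\Big)^{\frac1s}\le\eps_0\delta
\end{equation}
for every compact $C\subset\Omega$, then \eqref{R} holds.
\end{theorem}

The left side of \eqref{Mor} vanishes if $u\in\WW^{1,q}_{\mathrm{loc}}$. For $s<q$ it already vanishes if $\lambda^q|\{|\nabla u|>\lambda\}|\to0$ as $\lambda\to\infty$. Our main result is that some hypothesis of this kind is indispensable.

\begin{theorem}\label{T2}
Let $n\ge2$, $2\le p<q\le\infty$ and $\eps>0$. There exist $N$, an integrand $F\in\CC^\infty(\Mat)$ satisfying \textup{(H0)--(H4)}, a map $u\in\WW^{1,p}(\Omega,\R^N)$ and $c,\delta>0$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\F(u+\varphi)\ge\F(u)+c\int_\Omega|\nabla\varphi|^p$ whenever $\varphi\in\WW^{1,q}_0(\Omega,\R^N)$ and $\|\nabla\varphi\|_{\LL^q}<\delta$;
\item there is a set $\Sigma\subset\Omega$ with $|\Omega\setminus\Sigma|<\eps$ such that $\nabla u$ is essentially unbounded in every neighbourhood of every point of $\Sigma$;
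\item if $q<np/(n-1)$, then for every $s\in(1,q)$ we have $u\in\WW^{1,s}(\Omega,\R^N)$ and
\[
\sup_{B\subset\Omega}|B|^{\frac1q}\Big(\fint_B|\nabla u|^s\Big)^{\frac1s}<\infty,
\]
where $B$ ranges over balls.
\end{enumerate}
\end{theorem}

Thus, for $q\ge2$, partial regularity holds for all $\WW^{1,q}$-local minimizers if and only if $q\le p$. For $p<q<np/(n-1)$, the space $\WW^{1,q}_{\mathrm{loc}}$ cannot be replaced by $\bigcap_{s<q}\WW^{1,s}$, and the left side of \eqref{Mor} cannot be allowed to be merely finite.

The map in Theorem \ref{T2} is a sum of small bubbles. Each has two singular points at which $|\nabla u|$ grows like $\mathrm{dist}^{-n/q}$, so that small $\WW^{1,q}$ variations cannot move them. The identity of Knops and Stuart \cite{KS,Tah03} rules out smooth bubbles. We balance it by opposite forces acting at the two points, in analogy with the dipoles in Rivi\`ere's harmonic maps \cite{Riv}.

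The integrand is constructed after the map, by prescribing its first order jet on the range of $\nabla u$ and extending. This scheme is familiar from \cite{SY,MoSa}. Guerra and Tione \cite{GT} recently carried it out with supporting null Lagrangians to obtain a polyconvex integrand with a singular minimizer, and Section \ref{S:F} is close in spirit to their extension from a compact manifold.

Section \ref{S:prel} collects auxiliary results. Theorem \ref{T1} is proved in Section \ref{S:reg} and Theorem \ref{T2} in Section \ref{S:ex}.

\subsection{Notation}
\begin{itemize}
\item $\br z:=(1+|z|^2)^{1/2}$, and $\|g\|_{s,B}:=(\fint_B|g|^s)^{1/s}$.
\item $H[A;\xi]:=H(A+\xi)-H(A)-H'(A)\cdot\xi$ for a differentiable function $H$.
\item A \emph{quadratic null Lagrangian} is a linear combination of $2\times2$ minors.
\item The divergence of a matrix field is taken along rows.
\item $c$ and $C$ are positive constants that may change from line to line.
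\end{itemize}

\section{Preliminary results}\label{S:prel}
We use the following classical facts.
\begin{enumerate}[label=(P\arabic*)]
\item \emph{Lipschitz truncation} \cite{AF84,DKS}. For a ball $B$, $\varphi\in\WW^{1,1}_0(B,\R^N)$ and $\lambda>0$, there is $\varphi_\lambda\in\WW^{1,\infty}_0(B,\R^N)$ with $|\nabla\varphi_\lambda|\le C\lambda$ and $|\{\varphi_\lambda\ne\varphi\}|\le C\lambda^{-1}\int_{\{|\nabla\varphi|>\lambda\}}|\nabla\varphi|$. Here $C=C(n,N)$.
\item \emph{Gehring's lemma} \cite[Ch.~6]{Giu}. Let $1\le p_*<p$. If $\|g\|_{p,\frac12B}\le K_0\|g\|_{p_*,B}+\|f\|_{p,B}$ for all balls $B$ in a ball $\mathbb B$, then $\|g\|_{t,\frac12\mathbb B}\le C\|g\|_{p,\mathbb B}+C\|f\|_{t,\mathbb B}$ for $p\le t<p+\eps_1$. Here $\eps_1$ and $C$ depend on $n,p,p_*,K_0$.
\item \emph{Korn's inequality}, a consequence of Mikhlin's theorem. If a subspace $\Lb\subset\Mat$ contains no rank-one matrix and $P$ is the orthogonal projection onto $\Lb^\perp$, then $\|\nabla\varphi\|_{\LL^s}\le C\|P\nabla\varphi\|_{\LL^s}$ for $\varphi\in\WW^{1,s}_0$ and $1<s<\infty$.
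\item \emph{Ne\v cas's inequality} \cite{AG}. On a ball, $\inf_{a\in\R}\|f-a\|_{\WW^{-k,s}}\le C\|\nabla f\|_{\WW^{-k-1,s}}$ for $k=0,1$ and $1<s<\infty$.
\item If $O$ is open and connected, every $g\in\CC^\infty_c(O)$ with $\int g=0$ is the divergence of a field in $\CC^\infty_c(O,\R^n)$.
\item \cite{Dac} For continuous $D$, the function $D^\qc(z):=\inf_{\varphi\in\CC_c^\infty(B_1)}\fint_{B_1}D(z+\nabla\varphi)$ is either identically $-\infty$ or real-valued and quasiconvex. Quasiconvex functions are separately convex.
\end{enumerate}

\begin{lemma}\label{L:F0}
Let $\Lb$ and $P$ be as in \textup{(P3)}. There is $F_0\in\CC^\infty(\Mat)$ with $F_0=0$ on $\Lb$, $F_0(z)\ge|Pz|^p$, $|F_0^{(k)}(z)|\le C_k\br z^{p-k}$ for all $k$, and
\begin{equation}\label{sqc}
\int F_0[A;\nabla\varphi]\dd x\ge c\int\big(\br A^{p-2}|\nabla\varphi|^2+|\nabla\varphi|^p\big)\dd x
\end{equation}
for all $A$ and $\varphi\in\CC_c^\infty$. The constants depend only on $p$ and on the constants in \textup{(P3)} for $s=2,p$. Moreover, \eqref{sqc} persists, with $c/2$, if we add to $F_0$ a function $e$ with $\sup\br z^{2-p}|e''(z)|$ small enough.
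\end{lemma}
\begin{proof}
The last assertion follows from Taylor's formula. If $p=2$, take $F_0=|Pz|^2$. If $p>2$, put $g(z):=\br z^{p-2}|Pz|^2$, $k(z):=|Pz|^p$ and $a:=\br A$. Then
\[
g[A;\xi]\ge-C(a^{p-2}|\xi|^2+|\xi|^p),\qquad k[A;\xi]\ge c(|PA|^{p-2}|P\xi|^2+|P\xi|^p).
\]
If $|PA|\le\eps a$, then by treating $|\xi|\le\eps a$ and $|\xi|>\eps a$ separately we also get
\[
g[A;\xi]\ge a^{p-2}(|P\xi|^2-C\eps|\xi|^2)-C_\eps|\xi|^p.
\]
By (P3), $g+C_0k$ satisfies \eqref{sqc} if we fix $\eps$ small and then $C_0$ large. To make it smooth, multiply $k$ by $\zeta(|Pz|/(\eps'\br z))$, where $\zeta\ge0$ vanishes near $0$ and equals $1$ on $[1,\infty)$. This changes the Hessian by at most $C(\eps')^{p-2}\br z^{p-2}$, which is harmless for small $\eps'$.
\end{proof}

For $\nu\in[\frac32,2)$, put $\Phi(\xi):=\br\xi^\nu-1$ and $\Phi_\lambda(\xi):=\lambda^p\Phi(\xi/\lambda)$. The function $\Phi$ is convex, is comparable to $\min\{|\xi|^2,|\xi|^\nu\}$, and satisfies $\Phi(\xi)\le|\xi|^2$. If $\lambda\ge1$ and $|A|\le C\lambda$, then
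\begin{equation}\label{F0low}
F_0[A;\xi]\ge2^{-p}|P\xi|^p-C'\Phi_\lambda(\xi).
\end{equation}
For $|\xi|\le\lambda$ this is Taylor's formula, and for $|\xi|>\lambda$ it follows from $F_0\ge|P\cdot|^p$.

The next lemma is a variant of an inequality of Iwaniec and Sbordone \cite{IS}.

\begin{lemma}\label{L:D}
Let $d$ be a quadratic null Lagrangian and $\eps>0$. If $\nu$ is close enough to $2$, then
\[
D(\xi):=\max\{1,|\xi|\}^{\nu-2}\big(\eps|\xi|^2-d(\xi)\big)
\]
satisfies $\int D(\nabla\varphi)\ge0$ for all $\varphi\in\CC_c^\infty$.
\end{lemma}
\begin{proof}
Since $\int d(\nabla\varphi_\lambda)=0$, (P1) gives
\[
\int_{\{|\nabla\varphi|\le\lambda\}}d(\nabla\varphi)\le C\lambda^2\big|\{\varphi\ne\varphi_\lambda\}\cup\{|\nabla\varphi|>\lambda\}\big|\le C\lambda\int_{\{|\nabla\varphi|>\lambda\}}|\nabla\varphi|.
\]
Multiply by $(2-\nu)\lambda^{\nu-3}$ and integrate over $\lambda>1$. This yields
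\[
\int\max\{1,|\nabla\varphi|\}^{\nu-2}d(\nabla\varphi)\le C\,\frac{2-\nu}{\nu-1}\int_{\{|\nabla\varphi|>1\}}|\nabla\varphi|^\nu.\qedhere
\]
\end{proof}

We also need a weighted G\aa rding inequality; compare \cite{Zha}.

\begin{lemma}\label{L:Gar}
Let $D$ be continuous, $|D|\le C\Phi$ and $\int D(\nabla\varphi)\ge0$ for all $\varphi\in\CC_c^\infty$. Then $D^\qc$ is quasiconvex and $D^\qc(0)=0$. If $\chi\in\CC^\infty(\R^n,[0,1])$ vanishes outside $B_1$, then
\[
\int_{B_1}\chi\,(D^\qc+\Phi)(\nabla\varphi)\ge-C\int_{B_1}|\varphi|^2\qquad\text{for all }\varphi\in\WW^{1,2}(B_1,\R^N).
\]
\end{lemma}
\begin{proof}
The first claim follows from (P6). By separate convexity, $0=D^\qc(0)$ is at most the mean of $D^\qc$ over the matrices $(\pm\xi^a_i)$. Hence $|D^\qc|\le C\Phi$. For $\lambda,\eps\in(0,1)$, test the quasiconvexity at $0$ with $\min\{1,(\chi-\lambda)_+/(\eps\lambda)\}\,\varphi$:
\[
0\le\int_{\{\chi\ge(1+\eps)\lambda\}}D^\qc(\nabla\varphi)+C\int_{\{\lambda<\chi<(1+\eps)\lambda\}}\Big(\Phi(\nabla\varphi)+\frac{|\nabla\chi|^2|\varphi|^2}{\eps^2\lambda^2}\Big).
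\]
Integrate in $\lambda$ and use $|\nabla\chi|^2\le C\chi$. We obtain
\[
0\le\frac1{1+\eps}\int\chi D^\qc(\nabla\varphi)+C\eps\int\chi\Phi(\nabla\varphi)+\frac C\eps\int_{B_1}|\varphi|^2,
\]
and it remains to choose $\eps$ small.
\end{proof}

\begin{lemma}\label{L:alg}
Let the matrices $\mathsf H^a$ span the symmetric $n\times n$ matrices. If $\mathsf H^aX$ is symmetric for every $a$, then $X\in\R I$. Every trace-free matrix has the form $\sum_a\mathsf H^a\omega^a$ with antisymmetric $\omega^a$.
\end{lemma}
\begin{proof}
Such an $X$ is symmetric and commutes with all symmetric matrices, so $X\in\R I$. The second statement is dual to the first.
\end{proof}

\section{The regularity result}\label{S:reg}
Let $F$ and $u$ be as in Theorem \ref{T1}. All balls in this section are small and have centres in a fixed compact subset of $\Omega$. We write $\F(v;B)$ for the integral over $B$ and put $g:=1+|\nabla u|$.

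\subsection{Higher integrability}
For a ball $B$, let $\lambda=\lambda(B):=c\,\delta|B|^{-1/q}\ge1$. Here $c=c(n,N)$ is so small that the truncations $\varphi_\lambda$ in (P1) are admissible variations.

Let $p<t\le s$ and $\varphi\in\WW^{1,t}_0(B,\R^N)$. The integrands of $\F(u+\varphi_\lambda)$ and $\F(u+\varphi)$ agree almost everywhere outside a set of measure at most $C\lambda^{-t}\int_B|\nabla\varphi|^t$. On that set they differ by at most $C\lambda^p+C\lambda^{p-t}(|\nabla u|^t+|\nabla\varphi|^t)$. Therefore
\begin{equation}\label{almost}
\F(u;B)\le\F(u+\varphi;B)+C\lambda^{p-t}\int_B\big(|\nabla u|^t+|\nabla\varphi|^t\big).
\end{equation}

\begin{lemma}\label{L:RH}
If $\eps_0$ is small enough, there is $t_1\in(p,s)$ such that $\|g\|_{t_1,\frac12B}\le C\|g\|_{p,B}$ for all small balls $B$.
\end{lemma}
\begin{proof}
Let $B=B_r$, $r/2\le r_1<r_2\le r$ and $t\le\min\{s,p+1\}$. Put $\varphi:=\zeta(u-(u)_B)$, where $\zeta$ is a cut-off between $B_{r_1}$ and $B_{r_2}$. By (H3) and (H1),
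\[
c\int_{B_{r_1}}|\nabla u|^p\le\int_{B_{r_2}}F(x,u,\nabla\varphi)+C|B|\le\F(u;B_{r_2})+C\int_{B_{r_2}\setminus B_{r_1}}(|\nabla u|^p+|\nabla\varphi|^p)+C|B|.
\]
We bound $\F(u;B_{r_2})$ by \eqref{almost} with the variation $-\varphi$, noting that $\nabla(u-\varphi)=0$ on $B_{r_1}$. Hole filling, the iteration lemma \cite[Lemma 6.1]{Giu} and the Sobolev--Poincar\'e inequality then give
\[
\|g\|_{p,\frac12B}\le K_0\|g\|_{p_*,B}+C\big(\|g\|_{t,B}/\lambda\big)^{\frac{t-p}p}\|g\|_{t,B},\qquad p_*:=\frac{np}{n+p},
\]
with $K_0$ independent of $t$. Fix $p<t<t_1<\min\{s,p+1,p+\eps_1\}$, where $\eps_1$ is as in (P2). By \eqref{Mor}, the last term is at most $\eta\|g\|_{t,B}$, with $\eta=C\eps_0^{(t-p)/p}$.

Given a small ball $\mathbb B$, apply (P2) with $f:=\eta\,\mathsf M(g^t1_{\mathbb B})^{1/t}$, where $\mathsf M$ is the uncentred maximal operator. Since $t_1>t$, the maximal theorem gives
\begin{equation}\label{abs}
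\|g\|_{t_1,\frac12\mathbb B}\le C\|g\|_{p,\mathbb B}+C\eta\|g\|_{t_1,\mathbb B}.
\end{equation}
Now let $\Lambda:=\sup\{r^{n/p}\|g\|_{t_1,B(y,r)}:B(y,2r)\subseteq B\}$, which is finite. Cover $B(y,r)$ by $C(n)$ balls of radius $r/4$ centred in it, and apply \eqref{abs} to their doubles. This gives $\Lambda\le C\|g\|_{\LL^p(B)}+C\eta\Lambda$. For small $\eps_0$ the last term can be absorbed.
\end{proof}

\subsection{A Caccioppoli inequality and linearization}
Suppose that $u_0:=(u)_{x_0,2r}$ and $z_0:=(\nabla u)_{x_0,2r}$ satisfy $|u_0|+|z_0|\le M$, and that $E(x_0,2r)\le1$. Constants may now depend on $M$ and $\delta$. Lemma \ref{L:RH} gives $\|g\|_{t_1,B_r}\le C$.

Let $F^0:=F(x_0,u_0,\cdot)$ and $v=u+\varphi$ with $\varphi\in\WW^{1,t_1}_0(B_r,\R^N)$. By (H4) and the inequalities of H\"older, Jensen and Poincar\'e,
\[
\fint_{B_r}|F(x,v,\nabla v)-F^0(\nabla v)|\le Cr^{2\beta(1-p/t_1)}\big(1+\|\nabla\varphi\|_{t_1,B_r}^{t_1}\big).
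\]
Together with \eqref{almost}, this gives, for $\alpha:=\min\{\beta(1-p/t_1),\,n(t_1-p)/(2q)\}$,
\begin{equation}\label{frozen}
\fint_{B_r}F^0(\nabla u)\le\fint_{B_r}F^0(\nabla u+\nabla\varphi)+Cr^{2\alpha}\big(1+\|\nabla\varphi\|_{t_1,B_r}^{t_1}\big).
\end{equation}
No smallness of $\varphi$ is required here, so Evans's proof of the Caccioppoli inequality applies \cite{Eva86,AF87}. Indeed, let $a$ be affine with $|\nabla a|\le M+1$ and $|a(x_0)-u_0|\le r$. For the variations $-\zeta(u-a)$, the error in \eqref{frozen} is at most $Cr^{2\alpha}(r/(r_2-r_1))^{t_1}$, which the iteration lemma allows. Hence, for $\theta\in(0,\frac18)$,
\begin{equation}\label{Cacc}
\fint_{B_{\theta r}}|V(\nabla u-\nabla a)|^2\le C\fint_{B_{2\theta r}}\Big|V\Big(\frac{u-a}{\theta r}\Big)\Big|^2+C_\theta r^{2\alpha}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
We claim that there is $C_*=C_*(M)$ such that for every $\theta\in(0,\frac18)$ there is $\eps>0$ for which
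\[
\mu^2:=E(x_0,2r)+\eps^{-1}r^{2\alpha}\le\eps\quad\Longrightarrow\quad E(x_0,\theta r)\le C_*\theta^2\mu^2.
\]
Suppose not, and take counterexamples with $\eps_k\to0$, so that $r_k^{2\alpha}=o(\mu_k^2)$. Put
\[
w_k(y):=\frac{u(x_k+r_ky)-u_k-r_kz_ky}{r_k\mu_k},
\]
where $u_k$ and $z_k$ are the corresponding averages. Along a subsequence, $w_k\rightharpoonup w$ in $\WW^{1,2}(B_2)$ and $(x_k,u_k,z_k)$ converges. Let $\mathbb A$ be the value of $F_{zz}$ at the limit. The sequence $\mu_k^{1-2/p}w_k$ is bounded in $\WW^{1,p}$, and it tends to $0$ in $\LL^p$ if $p>2$.

Use \eqref{frozen} with $\varphi(x_k+r_ky)=r_k\mu_k\phi(y)$, where $\phi\in\CC_c^\infty(B_1)$, and divide by $\mu_k^2$. In the limit,
\[
\int\big(2\mathbb A[\nabla w,\nabla\phi]+\mathbb A[\nabla\phi,\nabla\phi]\big)\ge0.
\]
Thus $w$ solves a Legendre--Hadamard elliptic system with constant coefficients, and $|\nabla^2w|\le C$ on $B_{1/2}$. Apply \eqref{Cacc} to the affine maps corresponding to the first order Taylor polynomial of $w$ at $0$. We get $\limsup_k\mu_k^{-2}E(x_k,\theta r_k)\le C\theta^2$, a contradiction if $C_*>C$.

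The usual iteration \cite[Ch.~9]{Giu} now gives $E(x,r)\le Cr^{2\alpha}$ near each point of $\Omega_0$. So $\Omega_0$ is open and $u\in\CC^{1,\alpha}_{\mathrm{loc}}(\Omega_0)$. Also $|\Omega\setminus\Omega_0|=0$ by Lebesgue's theorem. Finally, $u\in\WW^{1,q}_{\mathrm{loc}}(\Omega_0)$, so the theorem of \cite{CC21} applies on $\Omega_0$ and improves the exponent to $\beta$.
\end{proof}

\section{A local minimizer that is not partially regular}\label{S:ex}
By H\"older's inequality it suffices to prove Theorem \ref{T2} for $p<q<np/(n-1)$. We put
\[
\gamma:=n/q,\qquad\kappa:=\gamma p-(n-1)\in(0,1).
\]
The construction involves a large number $\Xi$ and a large integer $m$, fixed in this order in Proposition \ref{P:supp}, and $N$ depends on $m$. Until then, all constants are independent of $m$ and $N$. This is possible because only boundedly many components of $\nabla u$ are nonzero near any regular point.

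\subsection{Tails and blocks}
For $X\in\R^{n\times n}$ let $\J(X):=(\tr X)^2-\tr(X^2)$. This is a quadratic null Lagrangian. It is nonnegative on positive semidefinite matrices and equals $-|X|^2$ on symmetric trace-free ones.

Let $\Gamma$ be the fundamental solution of the Laplacian and $\mathsf A:=\operatorname{diag}(2,1,\dots,1)$. The \emph{tail} $T$ is the list of $2n+1$ vector fields
\[
\nabla\Gamma,\qquad\nabla\partial_a\Gamma,\qquad(\nabla\partial_a\Gamma)\circ\mathsf A\qquad(1\le a\le n).
\]
It occupies the first $n(2n+1)$ components of $\R^N$, and $z^\flat$ denotes the corresponding rows of $z\in\Mat$.

Write $z^\flat=(X_0,\dots,X_n,X_{n+1}\mathsf A,\dots,X_{2n}\mathsf A)$. Let $\Lb$ consist of those $z$ for which all $X_i$ are symmetric and trace-free and all other rows vanish. Then $\nabla T\in\Lb$. The null Lagrangian $d_\flat(z^\flat):=-\sum_i\J(X_i)$ is positive definite on $\Lb$, so $\Lb$ contains no rank-one matrix. Let $F_0$ be given by Lemma \ref{L:F0}; its constants do not depend on $N$.

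At each $y\ne0$, the Hessians of the components of $T$ span the symmetric matrices. To see this, let a symmetric trace-free $X$ be orthogonal to all $\nabla^2\partial_a\partial_b\Gamma(y)$. The homogeneous function $X\cdot\nabla^2\Gamma=c_n|y|^{-n-2}\,Xy\cdot y$ then has zero Hessian at $y$. By Euler's relation its gradient and value vanish there too, whence $X=0$. So the second group of fields spans the hyperplane of trace-free matrices, and the third spans a different hyperplane.

In particular, $\nabla T$ is an immersion. It is injective, since $\nabla^2\Gamma(y)$ determines $\pm y$, while $\nabla^3\Gamma$ is odd and nowhere zero.

Next, choose smooth nonincreasing functions $\zeta_0,\zeta_1$. Let $\zeta_0=1$ on $[0,2]$ and $\zeta_0=0$ on $[3,\infty)$. Let $\zeta_1=1$ on $[0,3]$ and $\zeta_1=0$ near $[4,\infty)$. Define
\[
\ell^0(y):=-\zeta_0(|y|)y,\qquad\ell^a(y):=\zeta_1(|y|)y_ay,\qquad\ell(y,t):=(\ell^0,\ell^1,\dots,\ell^n,t\ell^0).
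\]
Gradients are always taken in $y$.

\begin{lemma}\label{L:block}
There is a quadratic null Lagrangian $d_\ell$ such that, for $|y|\le2$, $y'\in\R^n$ and $|t|,|t'|\le1$, the matrix $\xi:=\nabla\ell(y',t')-\nabla\ell(y,t)$ satisfies
\[
d_\ell(\xi)\ge\min\{|y-y'|,1\}^2+|t-t'|^2\ge c|\xi|^2.
\]
\end{lemma}
\begin{proof}
Write $\xi=(\xi^0,\dots,\xi^{n+1})$ and $v:=y'-y$. The matrix $\xi^0$ is positive semidefinite, and it equals $I$ if $|y'|\ge3$. If $|y'|\le3$, then $\xi^a=v_aI+v\otimes e_a$, so $\sum_{a=1}^n\J(\xi^a)=(n-1)(n+2)|v|^2$. Finally, $\xi^{n+1}=(t-t')I+t'\xi^0$, so $\J(\xi^{n+1})\ge|t-t'|^2-C\min\{|v|,1\}^2$. Take $d_\ell:=C_1^2\J(\xi^0)+C_1\sum_{a=1}^n\J(\xi^a)+\J(\xi^{n+1})$ with $C_1$ large.
\end{proof}

A \emph{block} with \emph{patch} $B(y_0,r)$, \emph{amplitude} $\lambda$ and \emph{tag} $t$ is the map $\lambda r\,\ell((y-y_0)/r,t)$. It is placed in a group of $n(n+2)$ components of $\R^N$, called its \emph{colour}. Distinct colours are disjoint from each other and from the tail components.

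\subsection{The map}
Cover $\{\frac12\le|y|\le1\}$ by finitely many balls $B(y_i,\frac1{16})$ centred in it. Let $W(y,t)$ be the sum, over all $i$ and all \emph{levels} $k\in\mathbb Z$, of the blocks with
\[
\text{patch }B(2^{-k}y_i,2^{-k-4}),\quad\text{amplitude }2^{k\gamma},\quad\text{tag }2^{-k\kappa}t,\quad\text{colour }(i,\,k\bmod m).
\]
Blocks of level $k$ are supported in $\{2^{-k-2}<|y|<\frac542^{-k}\}$. Hence, for $m\ge3$, blocks of the same colour have disjoint supports. Moreover,
\begin{equation}\label{scal}
r^{1-\gamma}W(y/r,t)=W(y,r^{-\kappa}t)\qquad\text{for }r\in2^{-m\mathbb N}.
\end{equation}

Let $e_\pm:=\pm e_1/2$ and $\varrho(y):=\min_\pm|y-e_\pm|$. Let $Z$ be the sum of the following blocks:
\begin{itemize}
\item the blocks of level $k\ge2$ of $W(y-e_+,1)$ and of $W(y-e_-,-1)$;
\item finitely many \emph{head blocks} of amplitude $1$ and tag $0$, each with a new colour, whose patches have radius $\frac1{64}$, are centred in $\{|y|\le5,\ \varrho\ge\frac14\}$ and cover this set.
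\end{itemize}
Then $Z$ is supported in $B_6$, and $Z=W(y-e_\pm,\pm1)$ for $|y-e_\pm|\le\frac18$.

Cover $\{5\le|y|\le7\}$ by finitely many unit balls centred in it. We call them \emph{outer balls} and assign them amplitude $1$. Let $\mathcal B$ consist of the outer balls and the patches of $Z$. Their union is connected, contains $\overline B_7\setminus\{e_\pm\}$, and lies in $B_8$.

For a ball $B$, let $\phi_B$ be the rescaling of a fixed bump function that is positive exactly on $B_1$. Define $\chi_B$ as $\phi_B/\sum_{B'\in\mathcal B}\phi_{B'}$ times a cut-off that equals $1$ on $\overline B_7$ and vanishes near the outer boundary of the union. The same quotient defines a partition of unity for the patches of $W$. The two partitions agree, up to translation, where $\varrho\le\frac18$.

Choose disjoint closed balls $\overline{B(x_j,R_j)}\subset\Omega$, $j\ge1$, with $R_{j+1}\le R_j/2$, with total measure less than $\eps$, and with dense union. Let $\Sigma$ be the complement of this union in $\Omega$. Every point of $\Sigma$ is a limit of centres $x_j$.

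Choose $r_j\in2^{-m\mathbb N}$, with $r_j/R_j$ and $r_{j+1}/r_j$ sufficiently small, such that $T_j(x):=r_j^{1-\gamma}T((x-x_j)/r_j)$ satisfies $|T_j|+|\nabla T_j|\le2^{-j}$ outside $B(x_j,R_j)$. This is possible since $\gamma<n$. Put $\lambda_j:=r_j^{-\gamma}$ and
\[
g_j(y):=r_j^{\gamma-1}\sum_{i\ne j}\big(T_i(x_j+r_jy)-T_i(x_j)\big),\qquad|y|<R_j/r_j.
\]
Then $\nabla g_j\in\Lb$ and $|\nabla g_j|\le r_j^\gamma$. Each component of $g_j$ is harmonic after a linear change of variables. Hence any given number of derivatives of the $g_j$ is as small as we like on $B_{12}$, uniformly in $j$.

With a smooth $\zeta$ that vanishes on $B_1$ and equals $1$ outside $B_2$, define
\[
u(x):=\sum_jr_j^{1-\gamma}\big[\zeta T+(\zeta-1)g_j+Z\big]\Big(\frac{x-x_j}{r_j}\Big).
\]
In the variable $y=(x-x_j)/r_j$ we have
\[
\nabla u=\lambda_j\nabla U_j(y)\quad\text{on }B(x_j,R_j),\qquad\text{where }U_j:=\zeta(T+g_j)+Z.
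\]
Outside the balls $B(x_j,6r_j)$ we have $\nabla u\in\Lb$.

For $1<s<q$, the $j$th summand has $\WW^{1,s}(\Omega)$-norm at most $Cr_j^{n/s-\gamma}$, so $u\in\WW^{1,s}(\Omega,\R^N)$. Near $x_j^\pm:=x_j+r_je_\pm$, the modulus $|\nabla u|$ is comparable to $|x-x_j^\pm|^{-\gamma}$. This proves Theorem \ref{T2}(ii). Moreover,
\[
|\nabla u|\le C+C\sum_j1_{B(x_j,R_j)}\operatorname{dist}(\cdot,\{x_j^+,x_j^-\})^{-\gamma}.
\]
A ball of radius $r$ meets boundedly many of the disjoint balls $B(x_j,R_j)$ with $R_j>r$, and $\sum_{R_j\le r}R_j^{n-\gamma s}\le Cr^{n-\gamma s}$. So the integral of $|\nabla u|^s$ over it is at most $Cr^{n-\gamma s}$, which proves (iii).

\subsection{The stress}
We now prescribe the values $f$ of $F$ and $\sigma$ of $F'$ along $\nabla u$.

Fix a smooth nonincreasing $f_1\ge0$ that is positive exactly on $[0,7)$, with $f_1(6)$ large. For large $\Xi$, choose $f$ smooth on $\R^n\setminus\{e_\pm\}$ with
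\begin{align*}
f&=f_1(|y|)\ \text{ for }|y|\ge\tfrac52,&f&\ge f_1(6)\ \text{ on }B_6,\\
f&=\Xi\varrho^{-\gamma p}\ \text{ for }\varrho\le\tfrac14,&f&\ge\Xi\varrho^{-\gamma p}\ \text{ on }B_2.
\end{align*}
We take $f_1(6)$ and $\Xi$ so large that
\begin{equation}\label{fbig}
\lambda_j^pf\ge4F_0(\lambda_j\nabla U_j)\quad\text{for all }j,\qquad\Xi|y|^{-\gamma p}\ge4F_0(\nabla W(y,t))
\end{equation}
for $0<|y|\le1$ and $|t|^{1/\kappa}|y|\le\frac18$.

For a vector field $v$, let $\mathsf C(v)_{kl}:=\frac1{n-1}(\partial_kv_l-\delta_{kl}\dv v)$. This field is divergence-free and has trace $-\dv v$. With $\hat y:=y/|y|$, put
\[
S_0:=-\frac{\gamma p\,|y|^{-\gamma p}}{(n-1)(n-\gamma p)}\,(n\hat y\otimes\hat y-I),\qquad S_1:=\frac{e_1\otimes y}{|y|^n}+\mathsf C\Big(\frac{y_1y}{|y|^n}\Big).
\]
Both are trace-free and locally integrable. For a radial function $a(r)$ we have
\[
\dv\big(a\,(n\hat y\otimes\hat y-I)\big)=(n-1)r^{-n}(r^na)'\,\hat y.
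\]
Hence $\dv S_0=\nabla|y|^{-\gamma p}$ away from $0$. This also holds across $0$, because no nonzero distribution supported at $0$ has the non-integer degree $-\gamma p-1$. Furthermore, $\dv S_1=|\mathbb S^{n-1}|\,\delta_0e_1$.

\begin{lemma}\label{L:S}
There are $b>0$ and a smooth trace-free field $S$ on $\R^n\setminus\{e_\pm\}$ with $\dv S=\nabla f$ there, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $S=(\Xi S_0\pm bS_1)(y-e_\pm)$ for $|y-e_\pm|\le\frac18$;
\item for $|y|\ge3$, $S$ does not depend on $\Xi$, and $|S|^2+|\nabla S|^2\le Cf$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S'$ be a smooth trace-free field given by the formula in (a) for $\varrho\le\frac14$, and by
\[
S'=-\frac1{n-1}\Big(|y|^{-n}\int_{|y|}^\infty r^nf_1'(r)\dd r\Big)(n\hat y\otimes\hat y-I)\qquad\text{for }|y|\ge\tfrac52.
\]
It satisfies (b), since $f_1$ is monotone and $|f_1'|^2\le Cf_1$. In the sense of distributions,
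\[
\dv(fI-S')=g-b\,|\mathbb S^{n-1}|(\delta_{e_+}-\delta_{e_-})e_1,
\]
where $g$ is smooth with compact support in the connected set $O:=B_3\cap\{\varrho>\frac18\}$.

Testing with constants gives $\int g=0$. Testing with $y$ gives $\int y\cdot g=b|\mathbb S^{n-1}|-n\int f$, and we choose $b$ so that this vanishes. By (P5), $g=\dv S''$ with $S''\in\CC^\infty_c(O)$. Since $\int\tr S''=-\int y\cdot g=0$, also $\tr S''=\dv v$ with $v\in\CC_c^\infty(O,\R^n)$. Take $S:=S'+S''+\mathsf C(v)$.
\end{proof}

On each $B\in\mathcal B$ we single out some components $U_j^a$, the \emph{carriers}, whose Hessians span the symmetric matrices. On a patch these are the components of $\ell^1,\dots,\ell^n$ in its block. On an outer ball they are the tail components.

By Lemma \ref{L:alg}, we can write $\chi_BS=\sum_a\nabla^2U_j^a\,\omega_B^a$ with antisymmetric $\omega^a_B$, the sum running over the carriers. We take the solution of least norm. Put $\omega:=\sum_B\omega_B$ and $\sigma^a_i:=\sum_l\partial_l\omega^a_{il}$. By antisymmetry,
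\begin{equation}\label{compat}
\dv\sigma=0,\qquad\sigma\cdot\partial_k\nabla U_j=\sum_{a,i,l}\partial_l\big(\omega^a_{il}\,\partial_i\partial_kU^a_j\big)=(\dv S)_k=\partial_kf.
\end{equation}
Also $|\omega|/\varrho+|\nabla\omega|\le C\varrho^{-\gamma(p-1)}$. Since $\gamma p<n$, $\omega$ is a compactly supported $\WW^{1,p'}$ field, and $\dv\sigma=0$ holds across $e_\pm$.

On $B(x_j,R_j)$ we use the rescaled quantities $\lambda_j^pf(y)$ and $\lambda_j^{p-1}\sigma(y)$, and elsewhere we use zero. The resulting stress on $\Omega$ belongs to $\LL^{p'}$ and is divergence-free.

We apply the same recipe to $W(\cdot,t)$, with $f=\Xi|y|^{-\gamma p}$ and $S=\Xi S_0+btS_1$. Then \eqref{compat} holds for $W$. Moreover $\sigma\cdot\partial_t\nabla W=0=\partial_tf$, because the carriers do not depend on $t$. By \eqref{scal}, for $|x-x_j^\pm|\le r_j/8$, the values of $\nabla u$, $f$ and $\sigma$ at $x$ coincide with those for $W$ at
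\begin{equation}\label{ident}
(y,t)=(x-x_j^\pm,\ \pm r_j^{-\kappa}).
\end{equation}

\subsection{Supporting functions}
Let $K$ consist of $0$ and the values of $\nabla u$ on $\Omega\setminus\{x_j^\pm:j\ge1\}$. Define the \emph{sheets} $\M_j$ and the \emph{family} $\M_0$ by
\begin{align*}
\M_j&:=\{\lambda_j\nabla U_j(y):|y|<11,\ y\ne e_\pm\},\\
\M_0&:=\{\nabla W(y,t):0<|y|\le1,\ \varrho:=|t|^{1/\kappa}|y|\le\tfrac1{16}\}.
\end{align*}
The two meanings of $\varrho$ agree under \eqref{ident}. All tags occurring in these sets have modulus at most $1$.

A point of $\M_j$ \emph{lies over} $B\in\mathcal B$ if $y\in B$. Its amplitude $\lambda$ is then $\lambda_j$ times that of $B$. We use the same language for $\M_0$ and the patches of $W$ of level $k\ge0$. In each case $|A|$ is comparable to $\lambda$. The \emph{rescaled parameters} near $A$ are the position divided by the radius of $B$ and, if $B$ is a patch, the tag of its block.

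A point is \emph{inner} if it lies on $\M_0$, or on a sheet with $|y|\le2$. Inner points lie over patches.

\begin{lemma}\label{L:sep}
Let $m$ be large and $A'\in K\cup\M_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $A$ lie over a patch, with amplitude $\lambda$, and let $|A'|\le2^{\gamma m/2}\lambda$. Let $\xi$ be the part of $(A'-A)/\lambda$ in the colour of this patch. Then
\[
d_\ell(\xi)\ge c|\xi|^2,\qquad|\xi|\ge c\min\{|A'-A|/\lambda,1\}.
\]
If $|\xi|$ is small, then $A$ and $A'$ are on the same sheet or are both values of $\nabla W$ with $\varrho\le\frac18$, and their rescaled parameters differ by at most $C|\xi|$.
\item Let $A=\lambda_j\nabla U_j(y)$ with $4\le|y|\le10$, and let $A'$ not be inner. Then $(A'-A)^\flat\in\Lb$ and $|(A'-A)^\flat|\ge c|A'-A|$. If $|A'-A|/\lambda_j$ is small, then $A'=\lambda_j\nabla U_j(y')$ with $|y'-y|\le C|A'-A|/\lambda_j$.
\end{enumerate}
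\end{lemma}
\begin{proof}
(a) Amplitudes of blocks of one colour are either equal or differ by a factor of at least $2^{\gamma m}$. The bound on $|A'|$ prevents $A'$ from coming from the support of a block of this colour with larger amplitude.

If the part of $A'$ in this colour is zero, Lemma \ref{L:block} with distant $y'$ gives $d_\ell(\xi)\ge1\ge c|\xi|^2$. If that part comes from a block of smaller amplitude, then $\xi$ changes by $O(2^{-\gamma m})$, which is harmless.

Otherwise it comes from a block of the same amplitude. Lemma \ref{L:block} gives $d_\ell(\xi)\ge c|\xi|^2$, and shows that the rescaled parameters differ by at most $C|\xi|$ when $|\xi|$ is small. For a head block, the amplitude determines the sheet. For a block of $W$ there are two cases. If $\varrho(A)\le\frac1{10}$, then $\varrho(A')\le\frac18$, and both points are values of $\nabla W$. If $\varrho(A)>\frac1{10}$, both points lie on sheets and have tags bounded away from zero. Tags coming from different points $x_j^\pm$ have opposite signs or ratio at least $2^{\kappa m}$, so the two sheets coincide. In all cases $|A'-A|\le C\lambda|\xi|$.

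(b) We have $A'^\flat\in\Lb$ and $|A'|\le C|A'^\flat|$. So only the case where $|(A'-A)^\flat|/\lambda_j$ is small needs proof. Since $\lambda_j$ is large, we then have $A'^\flat=\lambda_i\nabla T(y')+O(1)$ for some $i$ and $|y'|\ge2$. Comparing the parts $\nabla^2\Gamma$ and $\nabla^3\Gamma$ shows that both $\lambda_i|y'|^{-n}$ and $\lambda_i|y'|^{-n-1}$ are comparable to $\lambda_j$. Hence $|y'|\le C$ and $i=j$. The claim follows because $\nabla T$ is an injective immersion and $g_j$ is small.
\end{proof}

By the lemma, the following functions are well defined on $K\cup\M_0$:
\[
h:=f-2F_0,\qquad\tau:=\sigma-2F_0'.
\]
Here $f$ and $\sigma$ are the rescaled quantities. Both $h$ and $\tau$ vanish off the sheets and the family, and on the sheets for $|y|\ge7$. By \eqref{compat}, the differential of $h$ along each $\M_i$ is the restriction of $\tau$. By \eqref{fbig}, $h\ge f/2$. Together with Lemma \ref{L:S}(b), this gives
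\begin{gather}
|\tau(A)|^2\le C|A|^{p-2}h(A),\qquad h(A)\ge c|A|^p\ \text{ if }A\notin\Lb,\label{h1}\\
h(A)\ge c\,\Xi|A|^p\ \text{ if $A$ is inner, with $c$ independent of $\Xi$.}\label{h2}
\end{gather}

Choose $\eps'>0$ so small that $d_\flat\ge2\eps'|\cdot|^2$ on a conical neighbourhood of $\Lb$, and $d_\ell(\xi)\ge2\eps'|\xi|^2$ in Lemma \ref{L:sep}(a). Fix $\nu$ such that Lemma \ref{L:D} applies to both forms with this $\eps'$, and call the resulting functions $D_\flat$ and $D_\ell$. On the sets just described they are at most $-c\Phi$. We regard $D_\flat$ as a function of the tail rows, and $D_\ell$ as a function of the rows in the colour of the patch under consideration.

By \eqref{F0low}, we may fix $\Theta\ge1$ such that
\begin{equation}\label{Theta}
2F_0[A;\xi]\ge2^{-p}|P\xi|^p-(\Theta-1)\Phi_\lambda(\xi)
\end{equation}
whenever $A$ lies over a ball with amplitude $\lambda$.

\begin{proposition}\label{P:supp}
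One can choose $\Xi$, $m$ and $M,M',M''>0$ with the following property. Put $D_B:=MD_\flat$ for outer balls and $D_B:=M'D_\flat+M''D_\ell$ for patches. If $A$ lies over $B$ with amplitude $\lambda$, and $A'\in K\cup\M_0$, then
\begin{equation}\label{supp}
h(A')-h(A)-\tau(A)\cdot(A'-A)\ge\lambda^p\,(D_B+3\Theta\Phi)\Big(\frac{A'-A}\lambda\Big).
\end{equation}
Moreover, the right side is nonpositive if $A'\in\Lb$ and $|A'|/\lambda$ is large.
\end{proposition}
\begin{proof}
Divide matrices by $\lambda$, $h$ by $\lambda^p$ and $\tau$ by $\lambda^{p-1}$. Then all data are uniformly smooth in the rescaled parameters, and we may assume $\lambda=1$. Put $\xi:=A'-A$ and
\[
X:=h(A')-h(A)-\tau(A)\cdot\xi-3\Theta\Phi(\xi).
\]
We have $X\ge-C_0\Phi(\xi)$. For small $\xi$ this follows from Lemma \ref{L:sep} and Taylor's formula, and otherwise from $h\ge0$. For $|\xi|\ge1$ we also have $X\ge h(A')-C_0\Phi(\xi)$.

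\emph{Outer balls.} Suppose that $A'$ is not inner, or that $|A'|\le c_0$ for a small $c_0$. In both cases $C_0$ does not depend on $\Xi$, since the data for $|y|\ge3$ do not. Also $D_\flat(\xi)\le-c\Phi(\xi)$. In the first case this follows from Lemma \ref{L:sep}(b), and in the second from the closeness of $\xi^\flat$ to $-A^\flat\in\Lb$. We fix $M$ so large that $X\ge MD_\flat(\xi)$ and $MD_\flat(\xi)\le-3\Theta\Phi(\xi)$.

If $A'$ is inner and $|A'|\ge c_0$, then all terms of \eqref{supp} other than $h(A')$ are bounded by $C|A'|^p$, with $C$ independent of $\Xi$. By \eqref{h2}, we can fix $\Xi$ so that \eqref{supp} holds.

\emph{Patches.} For large $A'\in\Lb$ we have $D_\flat(\xi)\le-c\Phi(\xi)$. Fix $M'$ so that $M'D_\flat(\xi)\le-(C_0+3\Theta)\Phi(\xi)$ for these $A'$. By \eqref{h1} and $\nu<p$, there is then $R_0$ such that, for $|A'|\ge R_0$,
\[
X-M'D_\flat(\xi)\ge\begin{cases}0&\text{if }A'\in\Lb,\\ c|A'|^p&\text{if }A'\notin\Lb.\end{cases}
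\]
Consequently $X-M'D_\flat(\xi)\ge-C\min\{|\xi|^2,1\}$ for all $A'$.

If $|A'|\le2^{\gamma m/2}$, Lemma \ref{L:sep}(a) gives $D_\ell(\xi)\le-c\min\{|\xi|^2,1\}$. We fix $M''$, independently of $m$, so that \eqref{supp} follows.

Finally, let $|A'|>2^{\gamma m/2}\ge R_0$. If $A'\in\Lb$, its part in the colour of $B$ vanishes, so $D_\ell(\xi)\le0$. This also gives the last assertion. If $A'\notin\Lb$, then $M''D_\ell(\xi)\le CM''|A'|^\nu\le c|A'|^p$ once $m$ is fixed large enough.
\end{proof}

From now on, constants may depend on $m$.

\subsection{The integrand}\label{S:F}
Let $\U_\eta:=\{z:|z-A|<\eta\br A\text{ for some }A\in K\}$. By Lemma \ref{L:sep}, the nearest point projection $\pi_j$ onto $\M_j$ is smooth near the points of $\M_j$ with $\varrho\ge\frac1{128}$ and $|y|\le10$. Likewise, the projection $\pi_0$ onto $\M_0$ is smooth near the points of the sheets with $\varrho\le\frac1{32}$. After rescaling, the neighbourhoods and the bounds are uniform. Put
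\[
\psi_i(z):=h(\pi_iz)+\tau(\pi_iz)\cdot(z-\pi_iz),\qquad Q_i(z):=\br z^{p-2}|z-\pi_iz|^2.
\]

We define $(\psi,Q)$ on some $\U_{\eta_0}$ as follows. Near the $j$th sheet it equals $(\psi_0,Q_0)$ for $\varrho\le\frac1{64}$ and $(\psi_j,Q_j)$ for $\varrho\ge\frac1{32}$. In between, we interpolate with a cut-off function of $\varrho(\pi_jz)$. We also multiply $Q_j$ by a cut-off function of the parameter $y$ of $\pi_jz$, equal to $1$ for $|y|\le8$ and to $0$ for $|y|\ge9$. Near the remaining points of $K$ we set $\psi=Q=0$. Lemma \ref{L:sep} shows that these definitions are consistent.

The derivatives of $\psi$ and $Q$ of order $k\le3$ are bounded by $C\br z^{p-k}$. On $K$ we have $\psi=h$, $\psi'=\tau$, $Q=0$ and $Q'=0$. For a large constant $M_1$, to be fixed in Section \ref{S:min}, let
\[
H:=\psi+M_1Q.
\]
By \eqref{h1}, $H\ge\frac12M_1Q\ge0$.

\begin{lemma}\label{L:ext}
Let $M_1$ be large and $\eps''>0$. If $\eta$ is small enough, the following holds for $A_0\in K$, $|A-A_0|<\eta\br{A_0}$ and $z\in\U_\eta$.
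\begin{enumerate}[label=\textup{(\alph*)}]
\item If $A_0$ lies over $B$ with amplitude $\lambda$, then
\[
H[A;z-A]\ge\lambda^p(D_B+2\Theta\Phi)\big((z-A)/\lambda\big).
\]
If $A=A_0$ and $|z-A|<\eta\br A$, we may add $\frac12M_1Q(z)$ on the right.
\item If $A_0$ lies over no ball and $\lambda:=\br{A_0}$, then $H[A;z-A]\ge-\eps''\Phi_\lambda(z-A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale so that $\lambda=1$.

(a) Near $0$, $D_B$ is a quadratic form. Let $A'\to A_0$ along $\M_i$ in \eqref{supp}. This shows that the Hessian of $\psi_i$ at $A_0$ dominates that of $D_B+3\Theta\Phi$ at $0$ on the tangent space of $\M_i$. The Hessian of $Q_i$ is a positive multiple of the normal projection. So, for large $M_1$, the Hessian of $\psi_i+\frac12M_1Q_i$ dominates that of $D_B+\frac52\Theta\Phi$ on all of $\Mat$.

The same holds for $\psi+\frac12M_1Q$. Indeed, the two interpolated functions have the same first order jet at $A_0$, so the Hessian of the interpolant is a convex combination of theirs. By Taylor's formula, both assertions of (a) hold for $|z-A|\le\rho_0$, where $\rho_0=\rho_0(M_1)>0$ and $\eta\ll\rho_0$.

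Next, let $|z|\ge R$, with $R$ large and independent of $\eta$, and let $A'\in K$ satisfy $|z-A'|<\eta\br{A'}$. If $A'\notin\Lb$, then $H(z)\ge c|z|^p$, while all other terms are $O(|z|^\nu)$. If $A'\in\Lb$, the last assertion of Proposition \ref{P:supp} gives $(D_B+2\Theta\Phi)(z-A)\le-\frac12\Phi(z-A)$ for small $\eta$. This suffices, since $H[A;z-A]\ge-C|z|$ and $\nu>1$.

In the remaining range, $|z-A|\ge\rho_0$ and $|z|\le R$, the claim follows for small $\eta$ from \eqref{supp} by uniform continuity, thanks to the spare term $\Theta\Phi$.

(b) Here $H=M_1Q$ near $A_0$, so $H''(A_0)\ge0$ and $H(A)+|H'(A)|\le C\eta$. Use Taylor's formula for $|z-A|\le\rho_0(\eps'',M_1)$, and use $H(z)\ge0$ otherwise.
\end{proof}

For $A$ as in case (a), define the quasiconvex function
\[
\Psi_A(z):=F_0(z)+H(A)+H'(A)\cdot(z-A)+\lambda^p(D_B^\qc+\Theta\Phi)\big((z-A)/\lambda\big).
\]
In case (b), let $\Psi_A$ be the envelope, in the sense of (P6), of
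\[
z\mapsto F_0(z)+H(A)+H'(A)\cdot(z-A)-\eps''\Phi_\lambda(z-A).
\]
We take $\eps''$ so small that, by \eqref{sqc}, this function is quasiconvex at $A$. In both cases $\Psi_A\le F_0+H$ on $\U_\eta$, with equality at $A$.

We also have $\Psi_A(z)\le C\br z^p$ uniformly in $A$. This is clear for $\br z\ge c\lambda$. For $\br z\le c\lambda$, with $c$ small, we even have $\Psi_A\le F_0$. In case (b) this follows from the rescaled bound $H(A)+|H'(A)|\le C\eta$. In case (a) it follows by continuity from Lemma \ref{L:ext}(a) at $z=0\in K$, which leaves the margin $\Theta\Phi_\lambda(A)\ge c\lambda^p$.

Let $\hat F$ be the supremum of $F_0$ and all the $\Psi_A$. It is quasiconvex, satisfies $F_0\le\hat F\le C\br z^p$, and equals $F_0+H$ on $\U_\eta$.

To smooth it, let $\hat F_\epsilon$ be its mollification at scale $\epsilon$ by a product of even one-dimensional kernels. Then $\hat F_\epsilon$ is quasiconvex, and $\hat F_\epsilon\ge\hat F$ by separate convexity. Take a smooth cut-off $\chi$ that equals $1$ on $\U_{\eta/4}$, is supported in $\U_{\eta/2}$, and satisfies $|\chi^{(k)}|\le C\br z^{-k}$ for $k\le2$. Define
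\[
F:=F_0+\hat F_\epsilon+e,\qquad e:=\chi\,(\hat F-\hat F_\epsilon).
\]
The function $e$ is smooth and $|e''|\le C\epsilon\br z^{p-3}$. So, for small $\epsilon$, Lemma \ref{L:F0} shows that $F$ satisfies \eqref{sqc}. Thus $F$ is smooth and satisfies (H0)--(H4), with $G=F$. Moreover,
\begin{equation}\label{Fprop}
F\ge F_0+\hat F\ \text{ on }\Mat,\qquad F=2F_0+H\ \text{ on }\U_{\eta/4}.
\end{equation}
In particular $F'(\nabla u)=\sigma$, so $u$ is an extremal.

\subsection{A rigidity estimate}
Fix $j$ and work in the variable $y$, with $U:=U_j$. Let $\Pi(y)$ be the orthogonal projection onto the orthogonal complement of the following matrices:
\begin{itemize}
\item $\partial_1\nabla U,\dots,\partial_n\nabla U$, if $\varrho\ge\frac1{32}$;
\item these together with $\partial_t\nabla W(y-e_\pm,\pm1)$, if $\varrho<\frac1{32}$.
\end{itemize}
Put $\bar s:=2n/(n+1)\in(1,2)$. For $B\in\mathcal B$ with amplitude $\lambda_B$ and for $\varphi\in\WW^{1,q}(B_8,\R^N)$, let
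\[
\mathsf w_B:=\lambda_B^p|B|,\qquad\mathsf a_B:=\lambda_B^{-1}\|\nabla\varphi\|_{\bar s,B},\qquad\mathsf e_B:=\lambda_B^{-1}\|\Pi\nabla\varphi\|_{\bar s,B}.
\]
Since $\lambda_B$ is comparable to $|B|^{-1/q}$, we have $\mathsf e_B\le\mathsf a_B\le C\|\nabla\varphi\|_{\LL^q}$.

\begin{lemma}\label{L:rig}
$\sum_B\mathsf w_B\mathsf a_B^2\le C\sum_B\mathsf w_B\mathsf e_B^2$, with $C$ independent of $j$ and $M_1$.
\end{lemma}
\begin{proof}
Write
\[
\nabla\varphi=\sum_kv_k\,\partial_k\nabla U+\vartheta\,\partial_t\nabla W+\Pi\nabla\varphi,
\]
with $\vartheta=0$ where $\varrho\ge\frac1{32}$. Rescale a ball $B$ to unit size and unit amplitude.

For a carrier $U^a$ the term with $\vartheta$ is absent. Taking the curl, we see that the antisymmetric part of $\nabla^2U^a\,\nabla v$ has $\WW^{-1,\bar s}$-norm at most $C\mathsf e_B$. By Lemma \ref{L:alg}, the same bound holds for $\nabla v-\frac1n(\dv v)I$. Taking the curl again bounds $\nabla\dv v$ in $\WW^{-2,\bar s}$. Two applications of (P4) show that $v$ is within $C\mathsf e_B$, in $\LL^{\bar s}$, of a field $v_B$ with constant gradient $\mu_BI$.

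If $B$ is a patch of $W$, consider the last $n$ components of its block. There $\partial_k\nabla U=0$, and $\partial_t\nabla W$ is a constant multiple of $I$. Taking the curl and using (P4) shows that $\vartheta$ is close to a constant $\vartheta_B$. On the other balls $\vartheta=0$, and we put $\vartheta_B:=0$.

We now undo the rescaling. For a patch of level $k$ near $e_\pm$, put $c_B:=v_B(e_\pm)$. Then $\mathsf w_B$ is comparable to $2^{-k(1-\kappa)}$, and
\begin{equation}\label{loc}
\mathsf a_B\le C\big(\mathsf e_B+2^k|c_B|+|\mu_B|+2^{-k\kappa}|\vartheta_B|\big),\qquad2^k|c_B|\le C\mathsf a_B.
\end{equation}
Up to scaling, there are only finitely many configurations of two intersecting balls. So, for intersecting $B$ and $B'$,
\begin{equation}\label{chain}
2^k|c_B-c_{B'}|+|\mu_B-\mu_{B'}|+2^{-k\kappa}|\vartheta_B-\vartheta_{B'}|\le C(\mathsf e_B+\mathsf e_{B'}).
\end{equation}
The analogous estimates, with $k=0$, hold for head patches and outer balls. Balls of equal or consecutive levels near the same point are joined by chains of bounded length.

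Let $\mathcal E:=\sum_B\mathsf w_B\mathsf e_B^2$. We use the discrete Hardy inequalities
\[
\sum_{k\ge0}2^{\alpha k}|x_k|^2\le C\sum_{k\ge0}2^{\alpha k}|x_{k+1}-x_k|^2\qquad\text{if }\alpha>0\text{ and }x_k\to0,
\]
\[
\sum_{k\ge0}2^{\alpha k}|x_k|^2\le C|x_0|^2+C\sum_{k\ge0}2^{\alpha k}|x_{k+1}-x_k|^2\qquad\text{if }\alpha<0.
\]
By \eqref{loc}, $c_B\to0$ as $k\to\infty$. The first inequality, with $\alpha=1+\kappa$, and \eqref{chain} give $\sum\mathsf w_B4^k|c_B|^2\le C\mathcal E$ at each of the points $e_\pm$.

On the finitely many balls of bounded level, the fields $v_B$ agree up to $C\mathcal E^{1/2}$. They are therefore of size at most $C\mathcal E^{1/2}$ at both $e_+$ and $e_-$. Since $e_+\ne e_-$, it follows that $|v_B|+|\mu_B|\le C\mathcal E^{1/2}$ on these balls. The same bound holds for $\vartheta_B$, which vanishes on head patches.

The second inequality, with $\alpha=\kappa-1$ for $\mu_B$ and $\alpha=-1-\kappa$ for $\vartheta_B$, now controls the remaining terms in \eqref{loc}.
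\end{proof}

\subsection{Local minimality}\label{S:min}
\begin{proof}[Proof of Theorem \ref{T2}]
Only (i) remains. We transport the balls $B$, their amplitudes $\lambda_B$ and the functions $\chi_B$ of all the bubbles to $\Omega$, and denote the union of the balls by $O$. The balls have bounded overlap, $\lambda_B$ is comparable to $|B|^{-1/q}$, and Lemma \ref{L:rig} holds for the sum over all of them.

Let $\varphi\in\WW^{1,q}_0(\Omega,\R^N)$ with $\|\nabla\varphi\|_{\LL^q}<\delta$. For $\eta_1\le\eta/4$, put
\[
O':=\{x\in O:|\nabla\varphi|\le\eta_1|\nabla u|\},\qquad\mathcal Q:=Q(\nabla u+\nabla\varphi)\,1_{O'}.
\]
If $x\in B$, then \eqref{Fprop}, \eqref{Theta} and $\hat F\ge\Psi_{\nabla u(x)}$ give
\[
F[\nabla u;\nabla\varphi]\ge2^{-p}|P\nabla\varphi|^p+\tfrac12M_1\mathcal Q+\lambda_B^p(D_B^\qc+\Phi)(\nabla\varphi/\lambda_B).
\]
On $O'$ we have used Lemma \ref{L:ext}(a) instead of $\hat F\ge\Psi_{\nabla u(x)}$. If $\sum_B\chi_B(x)<1$, then $\nabla u(x)\in\Lb$ and $F$, $F'$ vanish at $\nabla u(x)$. In that case the same inequality holds without its last term, because $F_0\ge|P\cdot|^p$ and $H\ge\frac12M_1Q$.

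We combine these inequalities with the weights $\chi_B$ and $1-\sum_B\chi_B$, and integrate. Since $u$ is an extremal, $\F(u+\varphi)-\F(u)=\int_\Omega F[\nabla u;\nabla\varphi]$. Apply (P3) to the first term. On each ball, apply Lemma \ref{L:Gar} to $\varphi-(\varphi)_B$, and then the Sobolev--Poincar\'e inequality, which is available because $\bar s\ge2n/(n+2)$. We obtain
\begin{equation}\label{fin1}
\F(u+\varphi)-\F(u)\ge c\int_\Omega|\nabla\varphi|^p+\frac{M_1}2\int_\Omega\mathcal Q-C_1\sum_B\mathsf w_B\mathsf a_B^2,
\end{equation}
with $C_1$ independent of $M_1$.

By the definition of $Q$ and Taylor's formula, on $B\cap O'$ we have
\[
|\Pi\nabla\varphi|^2\le C\lambda_B^{2-p}\mathcal Q+C\eta_1|\nabla\varphi|^2.
\]
On $B\setminus O'$ we have $|\nabla\varphi|\ge c\eta_1\lambda_B$. Put $X_B:=\fint_B|\nabla\varphi/\lambda_B|^p$, so that $X_B\le C\delta^p$. Since $2/\bar s=1+1/n$,
\[
\lambda_B^{-2}\|1_{B\setminus O'}\nabla\varphi\|_{\bar s,B}^2\le C(\eta_1)X_B^{2/\bar s}\le C(\eta_1)\,\delta^{p/n}X_B.
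\]
Therefore
\[
\mathsf w_B\mathsf e_B^2\le C\int_B\mathcal Q+C\eta_1\mathsf w_B\mathsf a_B^2+C(\eta_1)\,\delta^{p/n}\int_B|\nabla\varphi|^p.
\]
Sum over $B$ and use Lemma \ref{L:rig}. The sum $\sum_B\mathsf w_B\mathsf a_B^2$ is finite, so for small $\eta_1$ the middle term can be absorbed:
\begin{equation}\label{fin2}
\sum_B\mathsf w_B\mathsf a_B^2\le C_2\int_\Omega\mathcal Q+C(\eta_1)\,\delta^{p/n}\int_\Omega|\nabla\varphi|^p,
\end{equation}
with $C_2$ independent of $M_1$.

We now fix $M_1\ge2C_1C_2$, large enough for Section \ref{S:F}. We then fix $\eta$, the integrand $F$ and $\eta_1$, and finally take $\delta$ small. Inequalities \eqref{fin1} and \eqref{fin2} give (i).
\end{proof}

\begin{remark}
For $p=2$, adding a small multiple of $d_\flat$ to $F$ yields $F(z)\ge c|z|^2$ and preserves all conclusions of Theorem \ref{T2}.

Three questions remain open here. In our example $N$ is large, and we do not know whether small $N$ is possible. The regular set of our example is open and dense, and we do not know whether it can be empty when $q<\infty$. For $q\ge np/(n-1)$, Theorem \ref{T2} shows that some a priori hypothesis is needed, but not that \eqref{Mor} is optimal.
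\end{remark}

\end{document}
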